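# SLₙ(ℤ) is invariably generated for n ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge3$ no proper subgroup of $\mathrm{SL}_n(\mathbb Z)$, or of $\mathrm{SL}_n(\mathbb Q)$, meets every conjugacy class. This answers questions of Kantor, Lubotzky and Shalev. It also shows that a finitely presented linear group can be invariably generated without being virtually solvable. The proof rests on a new arithmeticity criterion. Its main tool, an intersection theorem for thin Fuchsian groups, also proves the Lyndon–Ullman conjecture on groups generated by two rational parabolic matrices.

## 1. Introduction

A group is *invariably generated* (IG) if no proper subgroup meets all its conjugacy classes. It is *finitely invariably generated* (FIG) if there are finitely many conjugacy classes such that no proper subgroup meets all of them. Finite groups are IG by a theorem of Jordan. Virtually solvable groups are IG, and nonabelian free groups are not [Wi].

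Kantor, Lubotzky and Shalev proved that a linear group is FIG if and only if it is finitely generated and virtually solvable. They asked three questions about IG [KLS, Problems 6–8]:

- Is $\mathrm{SL}_n(\mathbb Z)$ IG for $n\ge 3$?
- Is $\mathrm{SL}_n(\mathbb Q)$ IG?
- Is every IG linear group virtually solvable?

Later results on lattices were negative. Non-elementary convergence groups are not IG [Ge]. Gelander and Meiri [GM1] found arithmetic groups with the congruence subgroup property that are not IG, and asked again about $\mathrm{SL}_3(\mathbb Z)$. Finitely generated groups that are IG but not FIG were constructed by Goffer–Lazarovich [GL] and Minasyan [Mi], as limits of small cancellation quotients. Cox and Thillaisundaram [CT] asked for natural examples.

**Theorem A.** *Let $n\ge3$, and let $\Gamma\le \mathrm{SL}_n(\mathbb Q)$ contain a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$. Then $\Gamma$ is invariably generated.*

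This answers the first question, and the second for $n\ge3$, positively. It answers the third negatively. It also shows that $\mathrm{SL}_3(\mathbb Z)$ is a finitely presented, residually finite group that is IG but not FIG. We do not decide the case of $\mathrm{SL}_2(\mathbb Q)$.

A *transvection* is a unipotent matrix $u$ with $\operatorname{rank}(u-1)=1$. Call a real matrix *rotational* if its eigenvalues of largest modulus are two simple eigenvalues $\lambda,\bar\lambda$, with $\lambda/\bar\lambda$ not a root of unity.

**Theorem B.** *Let $n\ge3$. A Zariski-dense subgroup of $\mathrm{SL}_n(\mathbb Q)$ that contains a transvection and a rotational element contains a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$.*

Venkataramana's criterion [Ve] requires unipotent elements in special relative position. Theorem B makes no such assumption, so it applies to elements known only up to conjugacy. For groups containing a transvection, it also settles the question of whether a thin subgroup of $\mathrm{SL}_3(\mathbb Z)$ can contain a complex element [GM2, Question 7.7].

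Our method has a second application.

**Theorem C.** *For every rational $q$ with $0<|q|<4$, the group generated by $\begin{pmatrix}1&1\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\q&1\end{pmatrix}$ is not free.*

This problem goes back to Lyndon and Ullman [LU]. It was known for various families of $q$, including all numerators up to $27$ other than $24$ [KK], and in general conditionally on the Greenberg–Shalom hypothesis [BFMV].

### The main tool

Let $G=\mathrm{PSL}_2(\mathbb R)$, viewed as real matrices of positive determinant modulo scalars. Fix a left-invariant Riemannian metric and a Haar measure $dg$. An element of $G$ is *rational* if an integer matrix represents it. Its *height* is the least operator norm of such a matrix.

A set $\mathcal M$ of rational elements is *polynomially dense at* $g_0\in G$ if there are a neighbourhood $O$ of $g_0$, a constant $B$, and arbitrarily large $k$ such that every point of $O$ is within $e^{-k}$ of an element of $\mathcal M$ of height at most $e^{Bk}$.

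For an integer $m\ge2$ put
$$U=\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\m&1\end{pmatrix},\qquad F=\langle U,L\rangle .$$
By ping-pong, $F$ is free on $U,L$. It embeds in $G$.

**Theorem D.** *If $\mathcal M$ is polynomially dense at almost every point of $G$, then $F\cap M^{-1}FM$ is non-cyclic for some $M\in\mathcal M$.*

Here is the idea. The limit set of $F$ has dimension greater than $1/2$. Hence, for $g$ in a set of positive measure, exponentially many pairs $x,y\in F$ keep $y^{-1}gx$ bounded. For rational $g$ there are only finitely many such bounded values, so enough pairs force relations.

A second moment estimate controls an $e^{-k}$-dense set of points $g$ for words whose length is a small multiple of $k$. The pigeonhole principle needs a large multiple. We close this gap by showing that the points $y^{-1}gx$ are again evenly spread *at the same scale* $e^{-k}$. The estimate can therefore be repeated any fixed number of times.

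Renormalizing pairs of Cantor sets follows Moreira–Yoccoz [MY], and the second moment argument is Marstrand's. Lemma 2 is an elementary entropy analogue of the multislicing estimates of Bénard–He [BH]. The use of Dirichlet's theorem in §4 is in the spirit of [BMS].

We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. The *size* of $\gamma\in\mathrm{SL}_n(\mathbb Q)$ is $\|\gamma\|$ times the least common denominator of its entries. Size is submultiplicative.

## 2. Proof of Theorem D

### 2.1. A Cantor set

Choose $A$ with $\sum_{1\le a,b\le A}(2m^2ab)^{-1}>1$. The matrices $L^aU^b$, for $1\le a,b\le A$, act by
$$z\mapsto \frac1{ma+1/(mb+z)} .$$
They map $[0,1]$ onto disjoint subintervals, with derivative between $(2m^2ab)^{-2}$ and $(m^2ab)^{-2}$. Let $W\subset F$ be the free monoid they generate. It is closed under transposition.

Let $K$ be the attractor of these maps, $\delta$ its Hausdorff dimension, and $\nu$ its normalized $\delta$-dimensional Hausdorff measure. We use the standard facts [Fa, Chapter 5] that $\nu$ is well defined, that intervals of length $r$ have measure $O(r^\delta)$, and that $\nu(xE)=\int_E|x'|^\delta d\nu$ for $x\in W$ and Borel $E\subset K$. The derivative bounds then give $1/2<\delta<1$. Put
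$$h=2\delta-1>0 .$$

For $x=\begin{pmatrix}*&b\\c&d\end{pmatrix}\in W$ we have $0\le b,c\le d$. Put $\xi_x=x(0)=b/d$ and $\ell(x)=2\log d$. Then
$$x=\begin{pmatrix}1&\xi_x\\0&1\end{pmatrix}\begin{pmatrix}1/d&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\c/d&1\end{pmatrix},\tag{1}$$
and $x'\asymp e^{-\ell(x)}$ on $[0,1]$. In particular $\ell(xy)=\ell(x)+\ell(y)+O(1)$. Appending a letter increases $\ell$ by at least $1$.

For $t\ge0$ let $W_t$ consist of the words with $\ell\ge t$ that have no proper prefix with $\ell\ge t$. On $W_t$ we have $\ell=t+O(1)$, and $\nu\asymp e^{-\delta t}\sum_{x\in W_t}x_*\nu$.

Identify $\mathbb P^1(\mathbb R)$ with $\mathbb R/\pi\mathbb Z$. Its distance, written $\operatorname{dist}$, is comparable to the usual one on $[0,1]$. The bound on $\nu$ gives
$$\#\{x\in W_t:\operatorname{dist}(\xi_x,z)\le r\}\lesssim (re^t)^\delta\qquad(r\ge e^{-t}).\tag{2}$$
For $g$ in a compact set and $x,y\in W_t$, formula (1) gives, using representatives of determinant one,
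$$\|y^{-1}gx\|\asymp 1+e^t\operatorname{dist}(g\xi_x,\xi_y).\tag{3}$$

### 2.2. Second moments

Given a compact set $\Omega'\subset G$, define
$$D_t(g)=\{(x,y)\in W_t^2: y^{-1}gx\in\Omega'\},\qquad D^*_t(g)=\{(x,y)\in W_t^2: ygx^{-1}\in\Omega'\}.$$
Let $N_{t,r}(g)$ count the pairs $(x,y),(\tilde x,\tilde y)\in D_t(g)$ with $|\xi_x-\xi_{\tilde x}|\le r$.

On $\mathbb R/\pi\mathbb Z$ let $\psi_t(z)=e^t\max(0,1-e^t|z|)$, and put
$$J_t(g)=\iint\psi_t(g\xi-\eta)\,d\nu(\xi)\,d\nu(\eta).$$
Then $0\le J_t\le e^t$, and $J_t$ is $O(e^{2t})$-Lipschitz on compact sets.

**Lemma 1.** *Let $\Omega\subset G$ be compact. With implied constants independent of $t$ and $r$:*

*(a) $\int_\Omega N_{t,r}\lesssim e^{2ht}r^h$ for $r\ge e^{-t}$. In particular $\int_\Omega|D_t|^2\lesssim e^{2ht}$.*

*(b) $\int_\Omega|D^*_t|^2\lesssim e^{2ht}$.*

*(c) There is a nonzero function $J\ge0$ in $L^2_{\rm loc}(G)$ with $\|J_t-J\|_{L^2(\Omega)}\lesssim e^{-ht/2}$.*

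*(d) If the constant $C_1$ and the set $\Omega'$ are large enough, then for $g\in\Omega$,*
$$J_{2t+C_1}(g)\lesssim e^{-ht}\sum_{(x,y)\in D_t(g)}J_t(y^{-1}gx).$$

*Proof.* Fix a smooth compactly supported function $\chi\ge 1_\Omega$. The image of $\chi\,dg$ under $g\mapsto g\xi$ has bounded density, uniformly in $\xi$.

For $\xi,\tilde\xi\in[0,1]$ at distance $\rho>0$, use $(z_1,z_2,z_3)=(g\xi,g\tilde\xi,g\infty)$ as coordinates on $G$. Haar measure becomes
$$c\prod_{i<j}|\sin(z_i-z_j)|^{-1}\,dz_1dz_2dz_3,$$
where $c$ is independent of $\xi,\tilde\xi$ because $\mathrm{PGL}_2(\mathbb R)$ is unimodular. On the support of $\chi$ we have $\operatorname{dist}(z_1,z_2)\asymp\rho$, and the other two distances are $\asymp1$.

There the vector $\partial/\partial z_1$ has norm $O(1/\rho)$, since a Möbius vector field of norm one vanishing at $z_2,z_3$ has size $\asymp\rho$ at $z_1$. Thus the image of $\chi\,dg$ under $g\mapsto(z_1,z_2)$ has a density $p$ with
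$$|p|\lesssim\rho^{-1},\qquad|\partial_1p|\lesssim\rho^{-2}.$$

Sort quadruples $(\xi,\tilde\xi,\eta,\tilde\eta)\in[0,1]^4$ by the dyadic size $\rho$ of $\max(|\xi-\tilde\xi|,e^{-t})$. Consider the conditions
$$\operatorname{dist}(g\xi,\eta)\lesssim e^{-t},\qquad \operatorname{dist}(g\tilde\xi,\tilde\eta)\lesssim e^{-t}.$$
On the support of $\chi$ they force $|\eta-\tilde\eta|\lesssim\rho$. They define a set of $\chi\,dg$-measure $O(e^{-2t}/\rho)$.

(a) By (2), there are $O(e^{4\delta t}\rho^{2\delta})$ relevant quadruples of words at scale $\rho$. By (3), they contribute $O(e^{2ht}\rho^h)$. Sum over $\rho\lesssim r$.

(b) Let $\varsigma$ be the rotation matrix of angle $\pi/2$. Then $x^{-1}=\varsigma x^{T}\varsigma^{-1}$, so
$$ygx^{-1}=\varsigma\,(y^T)^{-1}(\varsigma^{-1}g\varsigma)\,x^T\varsigma^{-1}.$$
Since $\ell(x^T)=\ell(x)$, each of $x^T,y^T$ is a word of $W_t$ followed by a word of bounded length. Apply (a) with larger compact sets.

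(c) Let $t\le t'\le t+1$ and $\Delta=\psi_{t'}-\psi_t$. Then $\int\chi\,|J_{t'}-J_t|^2dg$ is the $\nu^4$-integral of
$$\int\chi(g)\,\Delta(g\xi-\eta)\,\Delta(g\tilde\xi-\tilde\eta)\,dg .$$
This inner integral is $O(e^{-t}\rho^{-2})$. For $\rho\asymp e^{-t}$ this follows from the measure bound above. Otherwise it follows from $\int\Delta=0$ and the bound on $\partial_1p$.

The relevant quadruples have $\nu^4$-measure $O(\rho^{2\delta})$. Summing over $\rho\ge e^{-t}$ gives $O(e^{-ht})$, which proves convergence at the stated rate. The average of $J_t$ over each coset $\mathrm{SO}(2)g$ is $1/\pi$, so $J\neq0$.

(d) Decompose both copies of $\nu$ over $W_t$. Suppose that $\xi,\eta\in K$ and $\operatorname{dist}(gx\xi,y\eta)\le e^{-2t-C_1}$. Then $(x,y)\in D_t(g)$ by (3). Since $y^{-1}$ is $O(e^t)$-Lipschitz, also $\operatorname{dist}(y^{-1}gx\xi,\eta)\le e^{-t}/2$. Therefore
$$J_{2t+C_1}(g)\lesssim e^{2t}e^{-2\delta t}\sum_{D_t(g)}e^{-t}J_t(y^{-1}gx).\qquad\square$$

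### 2.3. An entropy inequality

All random variables below take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information.

For a random point $X$ of a Euclidean space, $[X]_s$ is the grid cube of side $e^{-s}$ containing it. In $G$ we use instead the Voronoi cells of a maximal $e^{-s}$-separated set. Put $H_s(X)=H([X]_s)$, and similarly for conditional entropy.

We often use that if one variable determines another up to $N$ choices, the corresponding conditional entropy is at most $\log N$. For example, in dimension three,
$$|H_s(X)-H_{s'}(X)|\le3|s-s'|+O(1).\tag{4}$$

Identify $Y\in\mathfrak{sl}_2(\mathbb R)$ with the quadratic form $v\mapsto\det(v,Yv)$. Then $x^{-1}Yx$ corresponds to $Y\circ x$. Write $Y(z)$ for the polynomial obtained by evaluating the form at $(z,1)$.

**Lemma 2.** *Let $Y$ be a random quadratic form and let $\tau,\sigma\ge0$. Let $b_1,b_2,b_3\in W$ satisfy $\ell(b_i)=\tau+O(1)$, and suppose the points $\xi_i=\xi_{b_i}$ are $e^{-\sigma}$-separated. Then for all $s$,*
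$$\sum_{i=1}^3H_s(Y\circ b_i)\ge H_{s-\tau}(Y)+H_s(Y)+H_{s+\tau}(Y)-O(\sigma+1).$$
*Without the separation assumption, this holds with error $O(\tau+1)$.*

*Proof.* By (1), $[Y\circ b_i]_s$ and the triple
$$[Y'']_{s-\tau},\quad [Y'(\xi_i)]_s,\quad [Y(\xi_i)]_{s+\tau}$$
determine each other up to $O(1)$ choices. The chain rule gives
$$H_s(Y\circ b_i)\ge H_{s-\tau}(Y)+H_s\big(Y(\xi_i),Y'(\xi_i)\mid[Y]_{s-\tau}\big)+H_{s+\tau}\big(Y(\xi_i)\mid[Y]_s\big)-O(1).$$
Together with (4), this proves the last assertion.

Now assume separation and sum over $i$. By Lagrange interpolation, the third terms add up to at least $H_{s+\tau}(Y)-H_s(Y)-O(\sigma+1)$.

For the second terms, write $Y(z)=\sum_j a_j(z-\xi_j)^2$. The pair $(a_j)_{j\ne i}$ is a linear function of $(Y(\xi_i),Y'(\xi_i))$, of norm $e^{O(\sigma+1)}$. Apply Han's inequality
$$H(X_1,X_2)+H(X_1,X_3)+H(X_2,X_3)\ge2H(X_1,X_2,X_3)$$
to $X_j=[a_j]_s$, conditionally on $[Y]_{s-\tau}$. The second terms add up to at least $2H_s(Y)-2H_{s-\tau}(Y)-O(\sigma+1)$. Adding the three contributions proves the lemma. $\square$

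### 2.4. Populations

From now on $k\to\infty$ along a sequence, and $t=k/10$. A *population* is a nonempty finite set $P=P(k)$ whose members $p$ have positions $g_p$ in a compact set $\Omega$ independent of $k$. Positions may coincide. The population is

- *spread* if every ball of radius $e^{-k}$ contains the positions of at most $e^{-3k+o(k)}|P|$ members;
- *alive* if $\min_pJ_t(g_p)\ge e^{-o(k)}$.

Fix $\Omega'$ as in Lemma 1(d). A *child* is a triple $(p,x,y)$ with $(x,y)\in D_t(g_p)$. Its position is $g'=y^{-1}g_px\in\Omega'$.

**Proposition 3.** *If $P$ is spread and alive, then some set of at least $e^{ht-o(k)}|P|$ children is spread and alive.*

We first transfer Lemma 1 to a spread population. Below, $\tilde\Omega$ denotes a sufficiently large compact set, independent of $k$, which may grow from line to line. The symbols $\tilde D,\tilde D^*,\tilde N$ are defined using $\tilde\Omega$ in place of $\Omega'$.

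For $f\ge0$ let $f^{[r]}(g)$ be the supremum of $f$ on the $r$-ball about $g$. Averaging over $e^{-k}$-balls gives
$$\sum_pf(g_p)\le e^{o(k)}|P|\int_{\tilde\Omega}f^{[e^{-k}]}.\tag{5}$$
For $x,y\in W_s$ with $s\le t$, the map $g\mapsto y^{-1}gx$ and its inverse are $O(e^t)$-Lipschitz. So moving $g$ by $O(e^{-k/2})$ only requires enlarging the compact set in the definitions of $D_s$ and $D_s^*$. Hence, for $0\le s\le t$ and $r\ge e^{-s}$,
$$\sum_p\tilde N_{s,r}(g_p)\le e^{2hs+o(k)}r^h|P|,\qquad\sum_p|\tilde D_s(g_p)|^2\le e^{2hs+o(k)}|P|.\tag{6}$$

Next apply (5) to $g\mapsto\sum_{D_t(g)}f(y^{-1}gx)$ and change variables. The resulting integral is at most $\int_{\tilde\Omega}|\tilde D_t^*|\,f^{[e^{-k/2}]}$. By Cauchy–Schwarz and Lemma 1(b),
$$\sum_{\text{children}}f(g')\le e^{ht+o(k)}|P|\,\big\|f^{[e^{-k/2}]}\big\|_{L^2(\tilde\Omega)}.\tag{7}$$

*Proof of Proposition 3.*

**Step 1: many children are alive.** Apply (5) to $f=|J_{2t+C_1}-J_t|$, which is $O(e^{4t})$-Lipschitz. By Lemma 1(c), its average over $P$ is exponentially small in $k$. Since $P$ is alive, $\sum_pJ_{2t+C_1}(g_p)\ge e^{-o(k)}|P|$. Lemma 1(d) now gives
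$$\sum_{\text{children}}J_t(g')\ge e^{ht-o(k)}|P|.$$

Fix $0<\varepsilon<1/10$. By (7) with $f=1$, the children with $J_t(g')<e^{-\varepsilon k}$ contribute at most $e^{ht-\varepsilon k+o(k)}|P|$ to this sum. Where $J_t>2e^{\varepsilon k}$, we have $J_t\le2|J_t-J_{\varepsilon k}|$. By (7) and Lemma 1(c), these children contribute at most $e^{ht-h\varepsilon k/2+o(k)}|P|$.

So at least $e^{ht-\varepsilon k-o(k)}|P|$ children have $J_t(g')\ge e^{-\varepsilon k}$. Letting $\varepsilon\to0$ slowly, we obtain an alive set $P'$ of children with
$$|P'|\ge e^{ht-o(k)}|P|.\tag{8}$$

It remains to find a spread subset containing half of $P'$. Choose $(p,x,y)$ uniformly from $P'$, and put $g=g_p$ and $Q=[g]_{k/2}$.

**Step 2: given $Q$, the word $x$ is almost independent of $p$.** By (2) and (3), $(Q,x)$ determines $y$ up to $O(1)$ choices. Hence (8) gives $H(x\mid p)\ge ht-o(k)$.

Given $Q$, all possible pairs $(x,y)$ lie in $\tilde D_t(\tilde g)$, for every $\tilde g\in Q$. By Jensen's inequality and (6),
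$$H(x\mid Q)\le\log\mathbb E|\tilde D_t(g)|\le\log\Big(\frac1{|P'|}\sum_p|\tilde D_t(g_p)|^2\Big)\le ht+o(k).$$
Since $Q$ is a function of $p$, we conclude that
$$I(p;x\mid Q)=o(k).\tag{9}$$

**Step 3: the word branches at every stage.** Fix an integer $N\ge1$ and put $\tau=t/N$. Let $x_j$ be the prefix of $x$ in $W_{j\tau}$. Fix $j<N$ and write $x_{j+1}=x_jb$, so that $\ell(b)=\tau+O(1)$. Let $\sigma=\varepsilon k$, where $0<\varepsilon<1/(10N)$ is fixed.

We claim that two copies $b,\tilde b$, conditionally independent given $(p,x_j)$, satisfy
$$\Pr\big(|\xi_b-\xi_{\tilde b}|\le e^{-\sigma}\big)\le e^{-h\sigma/2+o(k)}.\tag{10}$$

Partition $P'$ into classes according to $(p,x_j)$. By (3), the prefixes of $x$ and $y$ in $W_{j\tau}$ form a pair in $\tilde D_{j\tau}(g_p)$. By (6) and Cauchy–Schwarz, there are at most $e^{hj\tau+o(k)}|P|$ classes. So the classes with fewer than $S=e^{h(t-j\tau)-h\sigma/2}$ members have total probability at most $e^{-h\sigma/2+o(k)}$.

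The event in (10) implies that the full words satisfy $|\xi_x-\xi_{\tilde x}|\lesssim e^{-j\tau-\sigma}$. By (6), the remaining classes contribute probability at most
$$\frac{e^{2ht-h(j\tau+\sigma)+o(k)}|P|}{S\,|P'|}\le e^{-h\sigma/2+o(k)}.$$
This proves (10).

**Step 4: no entropy is lost at scale $e^{-k}$.** Fix a point $g_Q$ in each cell, and write $g=g_Q\exp Z$ with $|Z|\lesssim e^{-k/2}$. Put
$$f_j(s)=H_s(Z\circ x_j\mid Q,x_j).$$

Take three copies $b_1,b_2,b_3$ of $b$, conditionally independent given $(p,x_j)$. Apply Lemma 2 to the law of $Y=Z\circ x_j$ given $(Q,x_j,b_1,b_2,b_3)$, and average. By (10), the average error is $O(\varepsilon k)+o(k)$.

Each term on the left is at most $f_{j+1}(s)$, since conditioning reduces entropy. On the right, $Y$ is a function of $(p,x_j)$. So the extra conditioning on the $b_i$ lowers each term by at most
$$I(p;b_1,b_2,b_3\mid Q,x_j)\le3I(p;b\mid Q,x_j)\le3I(p;x\mid Q)=o(k).$$
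Here we used conditional independence, the chain rule and (9). As $\varepsilon$ is arbitrary, we get, uniformly in $s$,
$$f_{j+1}(s)\ge\tfrac13\big(f_j(s-\tau)+f_j(s)+f_j(s+\tau)\big)-o(k).$$

Let $S_N$ be a sum of $N$ independent variables uniform on $\{-1,0,1\}$, so that $\mathbb E|S_N|\le\sqrt N$. Iterating the last inequality and using (4) gives
$$f_N(k)\ge\mathbb E f_0(k+\tau S_N)-o(k)\ge f_0(k)-\frac{3t}{\sqrt N}-o(k).$$
The quantities $f_N(k)=H_k(Z\circ x\mid Q,x)$ and $f_0(k)=H_k(Z\mid Q)$ do not depend on $N$. Since $N$ is arbitrary,
$$H_k(Z\circ x\mid Q,x)\ge H_k(Z\mid Q)-o(k).\tag{11}$$

**Step 5: the children are spread.** We have
$$g'=(y^{-1}g_Qx)\exp(Z\circ x),\qquad|Z\circ x|\lesssim e^{t-k/2}.$$
The metric is left-invariant, and $H(y\mid Q,x)=O(1)$. So (11) implies
$$H_k(g'\mid Q,x,y)\ge H_k(g\mid Q,x,y)-o(k).$$
The triple $([g']_k,x,y)$ determines $Q$ up to $O(1)$ choices. Adding $H(Q,x,y)$ to both sides therefore gives
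$$H([g']_k,x,y)\ge H([g]_k,x,y)-o(k)\ge3k+ht-o(k).$$
The last inequality holds because each value of $([g]_k,x,y)$ has probability at most $e^{-3k+o(k)}|P|/|P'|$.

On the other hand, arguing as in Step 2 and using (7), (8) and Lemma 1(b),
$$H(x,y\mid[g']_k)\le\log\mathbb E|\tilde D_t^*(g')|\le ht+o(k).$$
Hence $H_k(g')\ge3k-o(k)$.

Let $n_0\asymp e^{3k}$ be the number of cells meeting $\tilde\Omega$, and let $\mu(C)$ be the probability that $g'\in C$. We have shown that $\sum_C\mu(C)\log(n_0\mu(C))=o(k)$. The negative terms add up to at least $-1$. By Markov's inequality, the cells with $\mu(C)\le e^{-3k+o(k)}$ carry at least half the mass, for a suitable $o(k)$. The members of $P'$ in these cells form the required population. $\square$

### 2.5. Conclusion

The support of $J\,dg$ has positive Haar measure. Choose a point of it at which $\mathcal M$ is polynomially dense, with data $O$, $B$ and a sequence $k\to\infty$. We may take $O$ bounded.

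By Lemma 1(c), there is $c>0$ such that, for large $k$, we have $J_t\ge c$ on a subset of $O$ of measure at least $c$. Choose a maximal $3e^{-k}$-separated set in this subset. Replace each point by an element of $\mathcal M$ within $e^{-k}$ of it and of height at most $e^{Bk}$. This gives a spread and alive population $P_0\subset\mathcal M$.

Fix an integer $R$ with $Rh/10>4B+1$, and apply Proposition 3 $R$ times. We obtain at least $e^{Rht-o(k)}|P_0|$ distinct triples $(M,X,Y)$ with the following properties: $M\in P_0$, each of $X,Y$ is a product of $R$ words of $W_t$, and $Y^{-1}MX$ lies in a compact set independent of $k$. Some $M$ occurs in at least $e^{Rht-o(k)}$ triples.

Represent this $M$ by an integer matrix of norm at most $e^{Bk}$. The integer matrices $Y^{-1}MX$ have the same determinant and bounded image in $G$. They therefore have norm $O(e^{Bk})$, and take $O(e^{4Bk})$ values. For large $k$, some value is taken by at least $e^k$ pairs $(X_i,Y_i)$. Then
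$$MX_iX_1^{-1}M^{-1}=Y_iY_1^{-1}.$$
In particular the $X_i$ are distinct. So $F\cap M^{-1}FM$ contains at least $e^k$ elements of word length $O(k)$ in $U,L$. A cyclic subgroup of a free group has at most $2l+1$ elements of length at most $l$. For large $k$ the intersection is therefore non-cyclic. This proves Theorem D. $\square$

## 3. Proof of Theorem C

Write $u(s)$ and $\bar u(s)$ for the upper and lower unitriangular matrices with off-diagonal entry $s$. Put $a=u(1)$, $b=\bar u(q)$ and $\Lambda=\langle a,b\rangle$. Replacing $b$ by its inverse if necessary, assume $q<0$.

Suppose that $\Lambda$ is free. Being nonabelian, it is free on $a,b$, and it embeds in $G$. The element $ab$ has trace $2+q\in(-2,2)$, so it is elliptic of infinite order. Some power $w_0$ of it thus has lower left entry $c_0$ with $0<|c_0|<1$.

As in Shimizu's lemma, put $w_{j+1}=w_jaw_j^{-1}$. For $j\ge1$,
$$w_j=u(\alpha_j)\,\bar u(c_j)\,u(-\alpha_j),\qquad c_j=-c_{j-1}^2,$$
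where $|\alpha_j|$ and the size of $w_j$ are at most $e^{O(2^j)}$. Conjugating each $w_j$ by a power of $a$ preserves these bounds and makes $\alpha_j\in[0,1]$. Pass to a subsequence with $\alpha_j\to\alpha$.

For bounded $s_1,s_2,s_3\in c_j\mathbb Z$, the group $\Lambda$ contains the element
$$u(\alpha_j)\,\big[\bar u(s_1)\,a\,\bar u(s_2)\,a\,\bar u(s_3)\big]\,u(-\alpha_j),$$
whose height is $e^{O(2^j)}$. The bracket has upper right entry $2+s_2$. It defines a diffeomorphism from $\{s_2\ne-2\}\subset\mathbb R^3$ onto the set of matrices in $\mathrm{SL}_2(\mathbb R)$ with nonzero upper right entry. Since $|c_j|=|c_0|^{2^j}$, the group $\Lambda$ is polynomially dense at almost every point.

Choose $m\ge2$ with $m/q\in\mathbb Z$, so that $F=\langle a^m,b^{m/q}\rangle$. As $F$ is discrete, Theorem D applies to $\Lambda\setminus F$. It gives $M\in\Lambda\setminus F$ with $F\cap M^{-1}FM$ non-cyclic.

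Let $T$ be the minimal $F$-invariant subtree of the Cayley tree of $\Lambda$. Its quotient by $F$ is a wedge of two circles, and its branch points are exactly the elements of $F$. The minimal subtree of $F\cap M^{-1}FM$ has a branch point and lies in $T\cap M^{-1}T$. Hence $F\cap M^{-1}F\ne\emptyset$, so $M\in F$, a contradiction. $\square$

## 4. Proof of Theorem B

Let $\Lambda$ satisfy the hypotheses. Vectors are columns and covectors are rows. A rational change of basis does not affect the conclusion.

By Zariski density, $\Lambda$ contains conjugate transvections $1+v_1\phi_1$ and $1+v_2\phi_2$ with $\phi_1v_2\neq0$ and $\phi_2v_1\ne0$. Use a rational basis consisting of $v_1$, $v_2$ and a basis of $\ker\phi_1\cap\ker\phi_2$. Taking powers, we find that $\Lambda$ contains $F$, for some $m\ge2$, in the upper left $2\times2$ block.

Let $v$ be the first basis vector and $\phi$ the second coordinate covector. Thus $U=1+mv\phi$ and $\phi\gamma v=\gamma_{21}$. Let $M(\gamma)$ be the upper left $2\times2$ block of $\gamma$, and put
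$$\Phi(\gamma)=\det M(\gamma)\cdot\gamma_{11}\,\gamma_{21}\,(\gamma^{-1})_{21}\cdot\big(M(\gamma)M(\gamma^{-1})\big)_{21}.$$
This is a nonzero regular function on $\mathrm{SL}_n$. For the last factor this uses $n\ge3$: it equals $1$ at $(1+E_{23})(1+E_{31})$, where the $E_{ij}$ are the matrix units.

We will apply Theorem D to the blocks $M(\gamma)$, and use the result to find $w\in\Lambda$ with $w_{21}=0\ne(w^{-1})_{21}$.

### 4.1. Elements with a very small entry

For a real matrix $\gamma$ with $\phi\gamma v\ne0$ and $\phi\gamma^2v\neq0$, define
$$E=\frac{\gamma}{\phi\gamma v},\quad a=Ev,\quad f=\phi E,\quad\theta=fa,\quad\epsilon=\frac{\|E\|}{|\theta|},\quad\omega=\frac{|\theta|}{|f||a|}.$$
These do not change when $\gamma$ is rescaled. We have $\phi a=fv=1$, so $1\le|a|,|f|\le\|E\|$. Therefore
$$\frac1{|\theta|},\ \frac1{|a|},\ \frac1{|f|},\ \frac{\|E\|}{|a||f|}\ \le\ \epsilon.\tag{12}$$

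**Lemma 4.** *There are $\gamma_j\in\Lambda$ and $c>0$ such that $\omega_j\ge c$ and $\epsilon_j\le e^{-c3^j}$, while $|a_j|$, $|f_j|$ and the size of $\gamma_j$ are at most $e^{O(3^j)}$.*

*Proof.* Let $\rho\in\Lambda$ be rotational. The normalized powers $|\lambda|^{-l}\rho^l$ accumulate on every member of a circle of real rank-two matrices $A_\vartheta$. Here $A_\vartheta$ acts by $e^{\pm i\vartheta}$ on the two dominant eigenlines, and by zero on the other generalized eigenspaces.

Since $A_0$ is not scalar, after conjugating $\rho$ in $\Lambda$ we may assume $\phi A_0v\ne0$. Then $\phi A_\vartheta v=C\sin(\vartheta-\vartheta_1)$ with $C\sin\vartheta_1\ne0$. So $\phi A_{\vartheta_1}v=0$, whereas $\phi A_{\vartheta_1}^2v=\phi A_{2\vartheta_1}v\ne0$.

As $\vartheta\to\vartheta_1$, the quantity $\epsilon(A_\vartheta)$ tends to $0$ and $\omega(A_\vartheta)$ tends to a positive limit $2\omega_*$. Thus we can choose a power $\gamma_0$ of $\rho$ with $\omega_0\ge\omega_*$ and with $\epsilon_0$ as small as we like.

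Given $\gamma$, choose $i\in\mathbb Z$ with $z=\theta+im\in[1,m+1)$, and put $\gamma'=\gamma U^i\gamma$. Then
$$zE'=E^2+im\,af,\qquad im=-\theta(1+O(\epsilon)).$$
Consequently
$$za'=-\theta\big(a+O(\epsilon|a|)\big),\qquad zf'=-\theta\big(f+O(\epsilon|f|)\big).$$
As long as $\omega\ge\omega_*/2$ and $\epsilon$ is small, it follows that
$$\omega'=\omega+O(\epsilon),\qquad|\theta'|\asymp|\theta|^3,\qquad\|E'\|\lesssim|\theta|^2,\qquad\epsilon'\lesssim|\theta|^{-1},$$
with constants depending only on $m$ and $\omega_*$.

Iterate from $\gamma_0$. If $\epsilon_0$ is small enough, induction gives $\log|\theta_j|\asymp3^j$, $\sum_j\epsilon_j=O(\epsilon_0)$ and $\omega_j\ge\omega_*/2$. The remaining bounds follow from $|a_j||f_j|\lesssim|\theta_j|$ and $\operatorname{size}(\gamma_{j+1})\lesssim|\theta_j|\operatorname{size}(\gamma_j)^2$. $\square$

### 4.2. Polynomial density

**Lemma 5.** *The set $\mathcal M=\{M(\gamma):\gamma\in\Lambda,\ \Phi(\gamma)\ne0,\ \det M(\gamma)>0\}$ is polynomially dense at almost every point of $G$.*

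*Proof.* Put $\hat a_j=a_j/|a_j|$ and $\hat f_j=f_j/|f_j|$. Let $S_j$ be the $n\times2$ matrix with columns $v,\hat a_j$. Let $T_j$ be the $2\times n$ matrix with rows $\hat f_j,\phi$.

Pass to a subsequence along which they converge to $S$ and $T$. By (12) and Lemma 4, the limits satisfy $\hat fv=\phi\hat a=0$ and $\hat f\hat a\ne0$. Hence $S$ and $T$ have rank two.

Let $\alpha,\beta$ range over a compact subset of $\mathbb R\setminus\{0\}$. Choose integers $i,l$ with
$$im=\beta|a_j|+O(1),\qquad lm=\beta|f_j|/\alpha+O(1).$$
We have
$$U^iE_jU^l=E_j+im\,vf_j+lm\,a_j\phi+ilm^2\,v\phi .$$
Divide by $lm|a_j|$ and use (12). This shows that $U^i\gamma_jU^l$ is a scalar multiple of
$$S_j\,b\,T_j+O(\epsilon_j),\qquad b=\begin{pmatrix}\alpha&\beta\\0&1\end{pmatrix}.\tag{13}$$

Let $\iota$ be the $n\times2$ matrix for which $M(\gamma)=\iota^T\gamma\iota$. By Zariski density, choose $\eta_0,\eta_1,\eta_2\in\Lambda$ such that
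$$C_0=\iota^T\eta_0S,\qquad C_1=T\eta_1S,\qquad C_2=T\eta_2\iota$$
are invertible and $(C_1)_{21}\ne0$.

The possible choices of $\eta_0$ are Zariski dense, so the closed sets $\{\gamma:\Phi(\eta_0\gamma)=0\}$ have empty intersection. By Noetherianity, finitely many of them do. Passing to a further subsequence, we can therefore fix $\eta_0$ so that $\Phi(\eta_0\gamma_j\eta_1\gamma_j\eta_2)\ne0$ for all $j$.

Now consider
$$\gamma=\eta_0\,U^i\gamma_jU^l\,\eta_1\,U^{i'}\gamma_jU^{l'}\,\eta_2,$$
with exponents chosen as above for two matrices $b,b'$. The value $\Phi(\gamma)$ is a nonzero polynomial of bounded degree in $(i,l,i',l')$. Changing these integers by $O(1)$, we may assume $\Phi(\gamma)\ne0$. The size of $\gamma$ is $e^{O(3^j)}$.

By (13), $M(\gamma)$ is within $O(\epsilon_j)$, in $\mathrm{PGL}_2(\mathbb R)$, of
$$\Psi_j(b,b')=(\iota^T\eta_0S_j)\,b\,(T_j\eta_1S_j)\,b'\,(T_j\eta_2\iota).$$
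The maps $\Psi_j$ converge, locally uniformly with their derivatives, to $\Psi(b,b')=C_0bC_1b'C_2$. Since $(C_1)_{21}\neq0$, the map $\Psi$ is a submersion onto a translate of the open Bruhat cell. Its restriction to $\beta\beta'\ne0$ therefore has an open image of full measure.

By the implicit function theorem, each point of this image has a neighbourhood that is covered, for all large $j$, by the $\Psi_j$-image of a fixed compact set of admissible parameters. Since $\epsilon_j\le e^{-c3^j}$, the lemma follows. $\square$

### 4.3. An exact zero

**Lemma 6.** *There is $w\in\Lambda$ with $w_{21}=0$ and $(w^{-1})_{21}\ne0$.*

*Proof.* By Theorem D and Lemma 5, there is $\gamma\in\Lambda$ with $\Phi(\gamma)\ne0$ such that, for $M=M(\gamma)$, the matrix group
$$\Delta=\{y\in F:M^{-1}yM\in F\}$$
is non-cyclic. (Passing from $G$ to matrices costs index at most two.) So $\Delta$ is a nonabelian free group, and its finite-index subgroups are Zariski dense in $\mathrm{SL}_2$.

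Regard $v$ and $\phi$ also as having two coordinates. Put $M'=M(\gamma^{-1})$ and $b=v-MM'v\in\mathbb Q^2$. Since $\Phi(\gamma)\ne0$, the matrix $MM'$ is not scalar and $b\ne0$.

For $y\in\Delta$ and $j,l\in\mathbb Z$, set $x=M^{-1}yM$ and
$$w=L^j\,y^{-1}\gamma x\,U^l\gamma^{-1}\in\Lambda.$$
Write the first two rows of $\gamma$ as $(M\ \ R)$. The first two rows of $y^{-1}\gamma x$ are then $(M\ \ y^{-1}R)$. The matrix $R$ sends the last $n-2$ coordinates of $\gamma^{-1}v$ to $b$. With $\psi=\phi L^j=(jm,1)$, we obtain
$$w_{21}=jm+\psi(y^{-1}-1)b+l\kappa q,\tag{14}$$
where
$$\kappa=m\gamma_{21}(\gamma^{-1})_{21}\ne0,\qquad q=1+jm\gamma_{11}/\gamma_{21}.$$
The coefficient of $l$ does not depend on $y$, and this lets us solve $w_{21}=0$ by congruences.

Choose an integer $N\ge1$ clearing the denominators of $m/\kappa$, $b/\kappa$ and $m\gamma_{11}/\gamma_{21}$. Write $\Delta(N)$ for the kernel of reduction modulo $N$ on $\Delta$. If $N\mid j$ and $y\in\Delta(N)$, then
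$$r(y)=\big(jm+\psi(y^{-1}-1)b\big)/\kappa$$
is an integer. By Dirichlet's theorem, we can choose $j\in N\mathbb Z$ so that $q$ is an arbitrarily large prime.

A Zariski-dense subgroup of $\mathrm{SL}_2(\mathbb Z)$ maps onto $\mathrm{SL}_2(\mathbb F_q)$ for all but finitely many primes $q$ [MVW]. Fix $j$ with $q$ so large that this holds for $\Delta(N)$, that $\kappa$ is a unit at $q$, and that $b$ is $q$-integral and nonzero modulo $q$.

Then $\psi y^{-1}b$ takes every value modulo $q$ as $y$ ranges over $\Delta(N)$. So $q\mid r(y)$ for all $y$ in some coset of $\Delta(Nq)$. For these $y$, taking $l=-r(y)/q$ gives $w_{21}=0$.

It remains to arrange $(w^{-1})_{21}\ne0$. With $v'=L^{-j}v$ we have
$$(w^{-1})_{21}=\phi\gamma x^{-1}\gamma^{-1}yv'+\frac{m\gamma_{21}}{q}\,r(y)\cdot\phi M^{-1}y^{-1}(MM')\,yv'.$$
Replace $y^{-1}$ everywhere by the adjugate $\bar y$. The right side becomes a polynomial in the four entries of $y$. Its first term has degree at most two. Its cubic part is a nonzero constant times
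$$(\psi\bar yb)\cdot\big(\phi M^{-1}\bar y\,(MM')\,yv'\big).$$

Suppose the polynomial vanishes on our coset, which is Zariski dense in $\mathrm{SL}_2$. Then it is divisible by $\det y-1$, so its cubic part is divisible by the irreducible quadric $\det y$. The first factor is a nonzero linear form, so the second factor is a constant multiple of $\det y$.

Thus $\phi M^{-1}(y^{-1}MM'y)v'$ is constant on $\mathrm{SL}_2$. But $MM'$ is not scalar, so the differences $y^{-1}MM'y-MM'$ span $\mathfrak{sl}_2$, by irreducibility of the adjoint representation. Since $\mathfrak{sl}_2\,v'$ is the whole plane, this gives $\phi M^{-1}=0$, a contradiction. $\square$

### 4.4. Arithmeticity

This last step is in the spirit of [Ve]. For a nonzero rational covector $f$, define the $\mathbb Q$-subspace
$$V_f=\{a\in\mathbb Q^n: fa=0,\ 1+Naf\in\Lambda\text{ for some integer }N\ge1\}.$$
We have $V_{fg^{-1}}=gV_f$ for $g\in\Lambda$. Moreover,
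$$a\in V_f,\quad a'\in V_{f'},\quad f'a=0\ne fa'\quad\Longrightarrow\quad a\in V_{f'}.\tag{15}$$
Indeed, conjugating $1+Na'f'$ by $1+Naf$ gives $1+N\big(a'+N(fa')a\big)f'$.

Put $V=V_\phi$ and $d=\dim V$. Take $w$ from Lemma 6, and apply (15) with $(a,f)=(wv,\phi w^{-1})$ and $(a',f')=(v,\phi)$. It gives $wv\in V$. The covector $\phi w^{-1}$ kills $wv$ but not $v$, so $d\ge2$.

For $g\in\Lambda$ with $\phi gv\ne0$, apply (15) with $f=\phi$ and $(a',f')=(gv,\phi g^{-1})$. It gives
$$V\cap g\ker\phi\subset V\cap gV.$$
The left side has dimension at least $d-1$. For Zariski-generic $g$, the right side has dimension $\max(0,2d-n)$. As $d\geq2$, this forces $d=n-1$, so $V=\ker\phi$.

Choose $n$ linearly independent covectors $\phi g_i^{-1}$ with $g_i\in\Lambda$. In the dual basis, $\Lambda$ contains all the matrices $1+NE_{ij}$, $i\ne j$, for some $N\ge1$. For $n\ge3$ these generate a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$ [Ti]. This proves Theorem B. $\square$

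## 5. Proof of Theorem A

Let $\Lambda\le\Gamma$ meet every conjugacy class of $\Gamma$. Every element of $\mathrm{GL}_n(\mathbb Z)$ has a positive power in $\Gamma$, and $\Lambda$ contains a conjugate of that power. In particular, $\Lambda$ contains a transvection.

**A rotational element.** The polynomial $X^3-X-1$ has one real root greater than $1$ and two non-real roots of modulus less than $1$. Take the inverse of its companion matrix, extended by the identity. It has a dominant pair $\lambda,\bar\lambda$.

No positive power of $\lambda$ is real. Such a power would lie in $\mathbb Q(\lambda)\cap\mathbb R=\mathbb Q$ and would be a unit of modulus greater than $1$. So this matrix and its positive powers are rotational, and $\Lambda$ contains a rotational element.

**Zariski density.** The polynomial $X^n-X-1$ has Galois group $S_n$ [Os]. Let $s\in\Lambda$ be conjugate to a positive power of its companion matrix, with eigenvalues $s_1,\dots,s_n$.

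The multiplicative relations among the $s_i$ span an $S_n$-invariant subspace of $\mathbb Q^n$ containing $(1,\dots,1)$. This subspace is proper, since some $s_i>1$. It is therefore the line through $(1,\dots,1)$. Thus the ratios $s_i/s_j$, for $i\ne j$, are distinct and different from $1$.

The Lie algebra of the Zariski closure of $\Lambda$ is $\operatorname{Ad}(s)$-invariant and contains a nonzero nilpotent. Hence it contains one root space of $s$. It is defined over $\mathbb Q$, so by Galois conjugation it contains all of them, and it equals $\mathfrak{sl}_n$.

By Theorem B, $\Lambda$ contains a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$.

**Finite index in $\Gamma$.** This is now clear if $\Gamma$ is commensurable with $\mathrm{SL}_n(\mathbb Z)$. In general, take the closures $\bar\Lambda\le\bar\Gamma$ in $\mathrm{SL}_n$ of the finite adèles. By the congruence subgroup property [BMS], $\Lambda$ contains a principal congruence subgroup. So both closures are open, and $\bar\Lambda\cap\mathrm{SL}_n(\mathbb Q)=\Lambda$.

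Let $S$ be the set of primes dividing the denominator of the trace of some element of $\Gamma$. The group $\Lambda$ has the same traces. An open subgroup of $\mathrm{SL}_n(\mathbb Q_p)$ is either compact or the whole group [Pr]. Hence the projections of both closures to $\mathrm{SL}_n(\mathbb Q_p)$ are onto for $p\in S$, and have compact image for $p\notin S$.

For $p\in S$, the subgroup $\bar\Lambda\cap\mathrm{SL}_n(\mathbb Q_p)$ is then open and normal in $\mathrm{SL}_n(\mathbb Q_p)$, so it is the whole group. Thus $\bar\Lambda$ contains the restricted product $G_S$ of the factors with $p\in S$.

For all but finitely many $p\notin S$, the projection of $\bar\Gamma$ contains the maximal compact subgroup $\mathrm{SL}_n(\mathbb Z_p)$, and so equals it. Therefore $\bar\Gamma/G_S$ is compact, and its open subgroup $\bar\Lambda/G_S$ has finite index. It follows that $[\Gamma:\Lambda]<\infty$.

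Finally, every element of $\Gamma$ has a fixed point on the finite transitive $\Gamma$-set $\Gamma/\Lambda$. By Jordan's theorem this set is a single point, so $\Lambda=\Gamma$. $\square$
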